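\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsfonts,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\tp}{top}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\title{On the Stable Birational Dimension of Moduli Spaces of Symplectic Bundles over Curves}
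\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli space of symplectic bundles of any rank on a very general complex curve of large genus $g$ is not stably birational to any variety of dimension less than $g^{0.79}/20$, and is not retract rational. A similar bound holds for Fermat curves of degree $2^h-1$. The obstruction comes from the generic gerbe of the moduli stack, at a $2$-adic valuation where its division algebra has a purely inseparable residue field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected complex projective curve of genus $g\ge2$, and let $M_X$ be the moduli space of semistable symplectic bundles of rank $2r$ on $X$. It is unirational of dimension $(g-1)r(2r+1)$. For $r=1$ it is the moduli space of rank two bundles with trivial determinant. Write
\[ 2r=nj,\qquad n=2^m,\qquad j \text{ odd}. \]
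Dhillon and Roy Chowdhury \cite{DR} showed that the essential dimension of the moduli stack exceeds $\dim M_X$ by $n$. The excess comes from the generic gerbe, which has period $2$ and index $n$. Here we use this gerbe to study the function field of $M_X$ itself. We ask how many parameters remain when purely transcendental ones are free of charge.

The \emph{retract dimension} $\rd(V)$ of a variety $V$ is the least dimension of a variety $Y$ for which there are rational maps $V\dashrightarrow Y\times\mathbb A^b\dashrightarrow V$ whose composition is defined and is the identity. Every variety stably birational to $V$ has dimension at least $\rd(V)$, and $\rd(V)=0$ exactly when $V$ is retract rational. Our main result is the following, see \ref{t:main}.

\begin{maintheorem}
Let $r\ge1$ and let $n$ be the largest power of $2$ dividing $2r$.
\begin{enumerate}
\item If $X$ is the Fermat curve of degree $2^h-1$ and $2^h\ge 2n^4$, then $\rd(M_X)\ge 2\cdot3^{h-2}$.
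\item If $X$ is very general of genus $g\ge 6n^8$, then $\rd(M_X)\ge g^{\log_43}/20$.
\end{enumerate}
\end{maintheorem}

Thus $M_X$ is not stably rational in these cases, and the least dimension in its stable birational class tends to infinity with $g$. For every odd $r$, the Fermat curve of degree $31$ is an example defined over $\mathbb Q$. The argument says nothing about small genus, and we do not claim that the exponent $\log_43=0.792\ldots$ is optimal.

Earlier results go in the positive direction. King and Schofield \cite{KS} proved rationality for vector bundles with fixed determinant and coprime rank and degree. Biswas and Hoffmann \cite{BH} proved it for symplectic bundles of odd degree, where the form takes values in a line bundle. Dubey and Pawar \cite{DP} showed that the stack of symplectic bundles is $\mathbb A^1$-connected. This is compatible with our theorem, because the points of $M_X$ that we use do not lift to the stack. We know of no published case with $g\ge3$ in which the stable rationality of $M_X$ is decided. Over nonclosed fields, Florence and Reichstein \cite{FR} used a Brauer class of period two to show that certain forms of $\overline M_{0,n}$ are not retract rational.

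A point of $M_X$ over a field $F$ gives an algebra $D$ of degree $n$ and a module over $D\otimes\cO_X$. We choose a $2$-adic field $F$ for which the maximal order of $D$ is commutative modulo $2$. The module then has a determinant, which is a point of the Jacobian with values in an inseparable extension $L$ of the residue field. Each Lubin--Tate factor of height $h$ of the Jacobian turns this point into an element $\eta\in L$. These elements satisfy
\[ c(\eta)=\eta^{2^h}, \]
where $c$ is a linear form induced by the reduced trace. For large $h$, a comparison of degrees shows that a general system of solutions cannot move along a rational curve. So the elements $\eta$ are invariants of $R$-equivalence, and they contain many independent parameters.

Reduction modulo $p$ as an obstruction to rationality is due to Koll\'ar \cite{Ko}, and was extended to stable rationality by Totaro \cite{To}. Division algebras with inseparable residue fields are studied in \cite{Sa} and \cite{GP}. The computation in \ref{l:pole} is the characteristic two case of the link between restricted Poisson structures and the Cartier operator in \cite{BK}. Lemma \ref{l:height} is close in spirit to the study of free rational curves on Fermat hypersurfaces in \cite{Sh}.

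Section 2 describes the division algebras and two norm maps attached to them. Section 3 contains three lemmas in characteristic two. In section 4 we define the invariants $\eta$ and construct a module for which they are general. Section 5 proves that they are constant along rational curves. The main results are deduced in section 6.

\section*{Notation}

\begin{tabular}{cl}
$k$ & An algebraically closed complete valued extension of $\mathbb Q_2$ with $|k^\times|=\mathbb R_{>0}$.\\
$O_k,\tilde k$ & Its valuation ring and its residue field.\\
$e$ & The number $n(n+1)/2$ if $j=1$, and $n^2-1$ if $j>1$. So $3\le e<n^2$.\\
$q,\pi$ & A power $q=2^h>(e+1)^2$, and an element of $k$ with $\pi^{q-1}=2$.\\
$\cG,\oplus$ & The Lubin--Tate group with logarithm $\sum_{i\ge0}T^{q^i}/2^i$, and its group law.\\
$O,\m,\kappa$ & The valuation ring, maximal ideal and residue field of a valued field $F$.
\end{tabular}

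\medskip
Valued fields have characteristic zero and satisfy $|2|<1$. Their rank is arbitrary unless we say otherwise.

\section{Fierce division algebras}

\subsection{Orders.}
Let $D$ be a central simple algebra of degree $n=2^m$ over a valued field $F$. Put $\|x\|=|\Nrd x|^{1/n}$ and $c=\Trd/n$. We use the word \emph{fierce} in the following narrow sense.

\begin{definition}\label{d:fierce}
The algebra $D$ is \emph{fierce} if it is a division algebra, $\|D^\times\|=|F^\times|$, and for all $x,y\in D$
\[ \|x+y\|\le\max(\|x\|,\|y\|),\qquad \|xy-yx\|\le|2|\,\|x\|\,\|y\|,\qquad |c(x)|\le\|x\|. \]
We then put $\Lambda=\{x:\|x\|\le1\}$, $R=\Lambda/2\Lambda$ and $L=\Lambda/\m\Lambda$. The rings $R$ and $L$ are commutative.
\end{definition}

\begin{lemma}\label{l:order}
The algebra $D$ is fierce if and only if it has an $O$-order $\Lambda'$, free of rank $n^2$, such that $\Lambda'/\m\Lambda'$ is a field, $[\Lambda',\Lambda']\subset2\Lambda'$ and $c(\Lambda')\subset O$. In that case $\Lambda'=\Lambda$, and the form $c(xy)$ is unimodular on $\Lambda$.
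\end{lemma}

\begin{proof}
Suppose $D$ is fierce. Then $L$ is a field and $c$ induces a linear form on it with $c(1)=1$. So $c(xy)$ is nondegenerate on $L$. Lifts of a $\kappa$-basis of $L$ are orthonormal. They span a subspace $W$ and have a unimodular Gram matrix, so $D=W\oplus W^\perp$. An element of $W^\perp$ of norm $1$ would have a residue orthogonal to $L$. Hence $W=D$, and the lifts form a basis of $\Lambda$.

Conversely, given $\Lambda'$, every nonzero element of $D$ is a scalar times a unit of $\Lambda'$. The conditions follow at once.
\end{proof}

We will use three consequences. An algebra stays fierce when the valuation is coarsened. It stays fierce over a valued extension with residue field $\kappa'$ when $L\otimes\kappa'$ is a field, for example over a completion or a Gauss extension. Finally, every order of a fierce algebra lies in $\Lambda$, so a unimodular one equals $\Lambda$.

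The formula $\{x,y\}=(xy-yx)/2$ defines a $\kappa$-bilinear Poisson bracket on $L$, and $c$ vanishes on all brackets. The derivations $\partial_x=\{x,\cdot\}$ are called \emph{Hamiltonian}.

\begin{lemma}\label{l:poisson}
Let $D$ be fierce.
\begin{enumerate}
\item We have $L^2\subset\kappa$, and the matrix $(\{x_i,x_l\})$ is invertible for a $2$-basis $x_1,\dots,x_{2m}$ of $L/\kappa$.
\item For $x\in\Lambda$ we have $x^2\in O+2\Lambda$, and $\partial_x^2+x\partial_x$ is Hamiltonian.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the map $\Phi:\Lambda\otimes\Lambda^{op}\to\End_O(\Lambda)$ given by left and right multiplication. It pulls the trace form back to $n^2$ times a unimodular form. Hence $|\det\Phi|=|2|^{mn^4}$.

Write $L$ as a tower of simple extensions of degrees $d_i>1$, generated by the residues of $x_i\in\Lambda$. Put $y_i=x_i\otimes1-1\otimes x_i$. The elements $(b\otimes1)\prod y_i^{a_i}$, with $b$ in a basis of $\Lambda$ and $0\le a_i<d_i$, form a basis of the source. Each $\Phi(y_i)$ is divisible by $2$, so $\sum(d_i-1)/2\le m$. As $\prod d_i=4^m$, there are $2m$ steps of degree $2$, and we have accounted for all of $|\det\Phi|$. A relation $\sum f_i\partial_{x_i}=0$ over $L$ would let us replace one $y_i$ in degree one by $\sum(f_i\otimes1)y_i$, whose image is divisible by an element of $2\m$. This is impossible. So $L/\kappa$ has $2m$ independent derivations $\partial_{x_i}$, which gives (1).

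For (2) we use the identity $[x^2,a]=2x[x,a]-[x,[x,a]]$. It shows that $[x^2,\Lambda]\subset4\Lambda$. If $x^2\notin O$, write $x^2-c(x^2)=\lambda y$ with $\|y\|=1$. Since $c(y)=0$, the residue of $y$ is not in $\kappa$, so $\partial_y\ne0$ and $\lambda\in2O$. Dividing the identity by $4$ gives the last assertion.
\end{proof}

\subsection{Involutions.}
Let $\sigma$ be a symplectic involution of a fierce algebra $D$. By the Skolem--Noether theorem $\sigma(x)$ is conjugate to $x$, so $\sigma(x)\equiv x$ modulo $2\Lambda$ for $x\in\Lambda$. Hence $\Lambda$ is the orthogonal sum of its symmetric part $\Lambda^+$ and its skew part $\Lambda^-$. The projector $(1-\sigma)/2$ induces a projector $\Delta_\sigma$ of $L$. Its image $\cS_\sigma$ has dimension $n(n+1)/2$ and is the orthogonal complement of its kernel. Expanding $\sigma(xy)=\sigma(y)\sigma(x)$ gives
\begin{equation}\label{e:BV}
\Delta_\sigma(xy)=x\Delta_\sigma(y)+y\Delta_\sigma(x)+\{x,y\}.
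\end{equation}
So $\Delta_\sigma$ is a differential operator of order at most two, and $\Delta_\sigma(1)=0$.

\begin{example}\label{x:standard}
Let $a_1,b_1,\dots,a_m,b_m\in O$ have $2$-independent residues. Let $D_0$ be the tensor product of the quaternion algebras $(a_i,b_i)$, with the usual generators $\alpha_i,\beta_i$. The $n^2$ square-free monomials in the generators span an order as in \ref{l:order}. So $D_0$ is fierce, and we call its residue field $L_0$. Every monomial other than $1$ is a scalar multiple of a bracket.

Let $\sigma_0$ be the symplectic involution that changes the signs of $\alpha_1,\beta_1$ and fixes the other generators. The skew monomials generate $L_0$.
\end{example}

\begin{lemma}\label{l:three}
There are $\sigma_0$-symmetric units $u,u'\in D_0$ such that the involutions $\sigma=u^{-1}\sigma_0(\cdot)u$ and $\sigma'=u'^{-1}\sigma_0(\cdot)u'$ satisfy $\cS_{\sigma_0}+\cS_\sigma+\cS_{\sigma'}=\ker c$.
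\end{lemma}

\begin{proof}
For $m=1$ take $u=u'=1$. Otherwise take $u=\alpha_2+\dots+\alpha_m$ and $u'=\beta_2+\dots+\beta_m$. We have $\Delta_\sigma=\Delta_{\sigma_0}+u^{-1}\partial_u$, and similarly for $\sigma'$. The derivation $\partial_u$ is linear over $\kappa(\alpha_1,\dots,\alpha_m)$ and multiplies $\prod_{i\in I}\beta_i$ by $\sum_{i\in I,\,i\ge2}\alpha_i$. So its kernel is $\kappa(\alpha_1,\dots,\alpha_m,\beta_1)$. By symmetry $\ker\partial_u\cap\ker\partial_{u'}=\kappa(\alpha_1,\beta_1)$, and this meets $\ker\Delta_{\sigma_0}$ in $\kappa$. Now take orthogonal complements.
\end{proof}

\subsection{Norms.}
A \emph{multiplicative law} of degree $d$ from $R$ to a commutative $O$-algebra $R'$ is a family of unital multiplicative maps $R\otimes S\to R'\otimes S$, homogeneous of degree $d$ and natural in the commutative $O$-algebra $S$. Given $\sigma$, let $Z_\sigma$ be the image of $O+2\Lambda^+$ in $\Lambda/4\Lambda$. It is a central subring.

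\begin{lemma}\label{l:laws}
Let $D$ be fierce.
\begin{enumerate}
\item The reduced norm induces a multiplicative law $\nu:R\to O/2n$ of degree $n$, and $\nu(x)=x^n$ in $R$.
\item The map $x\mapsto\sigma(x)x$ induces a multiplicative law $\nu_\sigma:R\to Z_\sigma$ of degree $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to check the identities on generic elements. After a Gauss extension we may therefore assume that $S=O$ and that $x$ is a unit.

Let $e_l$ be the coefficients of the characteristic polynomial of $y\in\Lambda$. All power sums $\Trd(y^l)$ lie in $nO$, so Newton's identities give $le_l\in nO$. Hence $\Nrd(1+2y)=1+\sum 2^le_l\in1+2nO$, and $\nu$ is well defined. Write $x^2=z+2y$ with $z\in O$. Then $(\Nrd x-z^{n/2})(\Nrd x+z^{n/2})\in4O$. The two factors are congruent modulo $2$, so both lie in $2O$. This proves (1).

The element $\sigma(x)x$ is symmetric and congruent to $x^2$ modulo $2$. By \ref{l:poisson} it lies in $O+2\Lambda^+$, so it is central modulo $4$. This gives multiplicativity. Replacing $x$ by $x+2y$ changes it by $2(\sigma(y)x+\sigma(x)y)$ modulo $4\Lambda$, and this is in $4\Lambda$.
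\end{proof}

We recall the trace construction of \cite[\S6.3]{De}. Let $\mu:R\to R'$ be one of these two laws, of degree $d$. By \cite{Ro} it amounts to a ring homomorphism $\Gamma^d(R)\to R'$ from the algebra of divided powers. Let $G$ be a commutative group scheme over $O/2n$, either finite and flat or a Jacobian. As $R$ is local, an $R$-point of $G$ lies in an affine open $\Spec B$. It gives a homomorphism $(B^{\otimes d})^{S_d}=\Gamma^d(B)\to R'$, and so an $R'$-point of $\Sym^dG$. Composing with the sum gives a map
\[ \mu_*:G(R)\to G(R'). \]
It is natural in $G$. Applying this to $G\times G$ shows that it is additive. We need two descriptions of it.
\begin{itemize}
\item On a Jacobian, $\mu_*$ applies $\mu$ to the transition functions of a line bundle. Indeed, the norm of the Poincar\'e bundle defines a morphism $\Sym^dG\to G$ whose pullback to $G^d$ is the sum.
\item Let $F$ have rank one and let $\xi\in\cG(R)$. If $\mu(T-\xi)=\prod(T-\lambda_l)$ over a ring containing $R'$, then $\mu_*\xi=\lambda_1\oplus\dots\oplus\lambda_d$. This is the definition, written in the coordinate $T$.
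\end{itemize}

\section{Three lemmas in characteristic two}

In this section $\kappa$ is a field of characteristic two and $K=\kappa(\tau)$ is a rational function field.

\subsection{A degree inequality.}

\begin{lemma}\label{l:height}
Let $z_0=1,z_1,\dots,z_{e+1}\in K$ be regular at $\tau=0$. Assume the following.
\begin{enumerate}
\item The elements $\sqrt{z_a}$ are linearly dependent over $K$, and there is a $K$-linear form $c$ on their span with $c(\sqrt{z_a})=z_a^{q/2}$ for all $a$.
\item Up to a scalar there is just one relation $\sum\theta_a\sqrt{z_a(0)}=0$ over $\kappa$. There are derivations $\delta_1,\dots,\delta_e$ of $\kappa$ such that the vectors $\theta,\delta_1\theta,\dots,\delta_e\theta$ are linearly independent.
\end{enumerate}
Then all $z_a$ lie in $\kappa$.
\end{lemma}

\begin{proof}
Write $z_a=f_a/f_0$, where the polynomials $f_a$ have no common factor and have maximal degree $H$. They are linearly dependent over $K^2$. Expand them in a basis of $\kappa[\tau]$ over $\kappa^2[\tau^2]$ consisting of elements of degree at most one. Cramer's rule then gives a relation $\sum U_a^2f_a=0$, where the $U_a\in\kappa[\tau]$ have no common factor and $\deg U_a\le(e+1)H/2$. Thus $\sum U_a\sqrt{z_a}=0$, and $U(0)$ is a nonzero multiple of $\theta$.

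Apply $c$ to this relation, and then apply $\delta_l$ to the coefficients. Since $q/2$ is even, we get
\[ \sum_a U_af_a^{q/2}=0,\qquad \sum_a(\delta_lU_a)f_a^{q/2}=0\quad(1\le l\le e). \]
These $e+1$ linear equations are independent, because they are so at $\tau=0$. Hence the vector $(f_a^{q/2})$ is proportional to the vector of their maximal minors. Its entries have no common factor, so $qH/2\le(e+1)^2H/2$. As $q>(e+1)^2$, we have $H=0$.
\end{proof}

\subsection{Poles of the bracket.}

\begin{lemma}\label{l:pole}
Let $L_0/\kappa$ be an extension with $L_0^2\subset\kappa$ and $2$-basis $x_1,\dots,x_{2m}$, and put $L=L_0(\tau)$. Let $L$ carry a $K$-bilinear Poisson bracket such that $(\{x_i,x_l\})$ is invertible and every $\partial_x^2+x\partial_x$ is Hamiltonian. Let $c:L\to K$ be a linear form which vanishes on brackets, with $c(1)=1$ and $c(L_0)\subset\kappa$. Then the functions $\{x_i,x_l\}$ have no pole at $\tau=\infty$.
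\end{lemma}

\begin{proof}
Define $\omega=\sum_{i<l}\omega_{il}\,dx_i\,dx_l\in\Omega^2_{L/K}$ by $\iota_{\partial_x}\omega=dx$. It is closed, and its matrix is inverse to $(\{x_i,x_l\})$. For a vector field $v$ put $\Theta(v)=\iota_{v^2}\omega+\iota_v\,d\iota_v\omega$. The identity $(fv)^2=f^2v^2+fv(f)v$ and Cartan's formulas give
\[ \Theta(fv)=f^2\Theta(v),\qquad \Theta(v+v')=\Theta(v)+\Theta(v')+d\,\omega(v,v'). \]
By hypothesis $\Theta(\partial_x)\equiv x\,dx$ modulo exact forms. For $v=\partial/\partial x_i=\sum_l\omega_{il}\partial_{x_l}$ we have $v^2=0$, and therefore
\[ \sum_l\frac{\partial\omega_{il}}{\partial x_i}\,dx_l\equiv\sum_l\omega_{il}^2\,x_l\,dx_l . \]
Expand elements of $L$ in the square-free monomials in the $x_i$. In an exact form the coefficient of $x_l\,dx_l$ is zero. Hence
\begin{equation}\label{e:cartier}
\omega_{il}^2=\text{the coefficient of $x_ix_l$ in $\omega_{il}$}.
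\end{equation}
Comparing pole orders, we see that $\omega_{il}$ has no pole at $\infty$. It remains to prove that the Pfaffian $P=\Pf(\omega_{il})$ has no zero there.

Let $\tp(f)$ be the coefficient of $x_1\cdots x_{2m}$ in $f$. It vanishes if $f\,dx_1\cdots dx_{2m}$ is exact. The de Rham cohomology of $L/K$ is the exterior algebra on the classes $x_i\,dx_i$. So by \eqref{e:cartier}, $\omega$ is the sum of $\sum\omega_{il}^2x_ix_l\,dx_i\,dx_l$ and of forms $df\wedge df'$. It follows that the divided powers $\omega^{[l]}$ are closed. It also follows, from $\omega^{[m]}=P\,dx_1\cdots dx_{2m}$, that $\tp(P)=P^2$. Moreover $\{x,f\}\,\omega^{[m]}=df\wedge dx\wedge\omega^{[m-1]}$ is exact, so the linear form $\tp(P\,\cdot)$ vanishes on brackets.

Write $\tp(Pf)=c(\lambda f)$ with $\lambda\in L$. Then $c(f\{x,\lambda\})=0$ for all $x$ and $f$, so $\lambda\in K$. Taking $f=1$ gives $\lambda=P^2$. Hence $c(f)=\tp(f/P)$. Since $c(L_0)\subset\kappa$, we conclude that $P\in L_0^\times$.
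\end{proof}

\subsection{Operators of order two.}

\begin{lemma}\label{l:RM}
Let $L_0$ be as in \ref{x:standard}. A $K$-linear differential operator of order at most two on $L_0(\tau)$ which kills $1$ and all skew monomials is zero.
\end{lemma}

\begin{proof}
Index the monomials by $I\in\mathbb F_2^{2m}$, and let the operator multiply the $I$th one by $\varphi(I)$. Its triple commutators with monomials vanish, so all third differences of $\varphi$ vanish. Compose $\varphi$ with an additive map to $\mathbb F_2$. We get a polynomial function $\phi$ of degree at most two, and we must show that $\phi=0$.

The skew monomials are the $n(n+1)/2$ points where a quadratic form $Q$ equals $1$. The function $\phi$ vanishes at these points and at $0$. A nonzero polynomial function of degree at most two is nonzero at no fewer than $n^2/4$ points. If $\phi\ne0$, then $1+Q+\phi$ is nonzero at no more than $n^2-n(n+1)/2-n^2/4<n^2/4$ points. But it is nonzero at $0$, a contradiction.
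\end{proof}

\section{Modules over the curve}

Until the end of section 6.2, $\cX$ is a smooth projective curve over $O_k$ with connected fibres of genus at least two. Its generic fibre is $X$ and its Jacobian is $\cJ$. We fix a section $P$ of $\cX$ and an integer $N>e$, and we assume:
\begin{quote}
(H) Over $O_k/2n$ there are homomorphisms $p_i:\cJ[2^\infty]\to\cG$ and $\iota_i:\cG\to\cJ[2^\infty]$ of $2$-divisible groups, for $1\le i\le N$, with $p_i\iota_l=\delta_{il}$.
\end{quote}
All valued fields will be extensions of $k$.

\subsection{The determinant of a lattice.}
A \emph{module} over $F$ is a pair $(D,E)$, where $D$ is central simple of degree $n$ and $E$ is a locally free right $D\otimes\cO_{X_F}$-module of rank $j$. We require the line bundle $\Nrd E$, defined by the reduced norms of the transition matrices, to be trivial. This holds if $E$ is \emph{hermitian}, meaning that it has a nonsingular hermitian form for a symplectic involution of $D$. Indeed, $E$ then corresponds to a symplectic bundle over $\overline F$.

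A \emph{framing} is an embedding $E\subset D^j\otimes\cO(dP)$ for some $d$. If $D$ is fierce, the \emph{lattice} of a framed module is the sheaf $\cE=E\cap(\Lambda^j\otimes\cO_{\cX_O}(dP))$. It does not change when $d$ is increased.

\begin{lemma}\label{l:lattice}
The lattice is locally free over $\Lambda\otimes\cO_{\cX_O}$. The line bundle $\cL=\det(\cE/2\cE)$ on $\cX_R$ satisfies $\nu_*\cL=0$ and lies in $\cJ[n](R)$.
\end{lemma}

\begin{proof}
By properness of the Quot scheme, $\cE$ is the unique extension of $E$ with finitely presented $O$-flat quotient. So $\cE/\m\cE$ is torsion free on a smooth curve over $L$. It is therefore locally free, and local bases lift.

The line bundle $\Nrd\cE$ is trivial, since it is trivial on $X_F$ and $\cJ$ is separated. At a point of the special fibre the ring $\Lambda\otimes\cO_{\cX_O}$ is local, so an invertible matrix is a product of elementary and diagonal ones. Hence its reduced norm modulo $2n$ is obtained by applying $\nu$ to its determinant modulo $2$. Thus $\nu$ takes $\cL$ to the trivial bundle. By \ref{l:laws}, $\cL^{n}$ is trivial.
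\end{proof}

The uniqueness in this proof shows that $\cE$ and $\cL$ commute with any base change of valuation rings which takes $\Lambda$ to the order of a fierce algebra.

\begin{definition}\label{d:inv}
Let $\xi_i\in\Lambda$ be a lift of the coordinate of $p_i(\cL)\in\cG[n](R)$. The framed module is \emph{small} if $D$ is fierce and $\|\xi_i\|\le|\pi|$ for all $i$. Its \emph{invariants} are then the residues $\eta_i\in L$ of $\xi_i/\pi$. They are well defined because $|2|<|\pi|$, and they are determined by their squares $z_i\in\kappa$.
\end{definition}

\subsection{Relations among the invariants.}

\begin{proposition}\label{p:relations}
Let $(D,E)$ be small over a valued field of rank one.
\begin{enumerate}
\item We have $c(\eta_i)=\eta_i^q$ for all $i$.
\item If $j=1$ and $E$ is hermitian, then $D$ has a symplectic involution $\sigma$ with $\eta_i+\eta_i^q\in\cS_\sigma$ for all $i$.
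\end{enumerate}
So for a hermitian module, $1,\eta_1,\dots,\eta_N$ span a space of dimension at most $e+1$.
\end{proposition}

\begin{proof}
We omit the index $i$. For (1) we may assume that $F$ is complete. By \ref{l:lattice} and naturality, $\nu_*\xi=0$. So the $\oplus$-sum of the $n$ eigenvalues of $\xi$ lies in $2nO$. Taking logarithms gives $\Trd(\log\xi)\in2nO$, that is, $c(\log\xi)\in2O$. The series $\log(\pi T)/\pi$ has integral coefficients tending to zero, and it reduces to $T+T^q$. Hence $c(\eta+\eta^q)=0$. Since $\eta^q\in\kappa$, this is (1).

For (2), let $\psi$ be the hermitian form and $\sigma$ its involution. Choose local bases $v_\alpha$ of $\cE$ with $v_\beta=v_\alpha\gamma$, and put $u_\alpha=\psi(v_\alpha,v_\alpha)$. Then $u_\beta=\sigma(\gamma)u_\alpha\gamma$. The algebra $D$ is fierce for the valuation of $F(X)$ given by the special fibre. Scale $\psi$ so that the $u_\alpha$ have norm $1$ for this valuation. Then $u_\alpha$ and $u_\alpha^{-1}$ are sections of $\Lambda\otimes\cO_{\cX_O}$.

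Modulo $2$ we have $u_\beta=\gamma^2u_\alpha$, and $\gamma^2$ is a scalar function by \ref{l:poisson}. So the coordinates of $(u_\alpha)$ in a basis of $\Lambda$ are sections of a line bundle of degree zero on $\cX_{O/2}$. One of them is nonzero on the special fibre, hence nowhere zero, and the others are constant multiples of it. Thus $u_\alpha\equiv f_\alpha u$ modulo $2$, with scalar functions $f_\alpha$ and a constant $u\in\Lambda^\times$. Evaluating at $P$ shows that we can take $u$ symmetric.

Replace $\psi$ by $u^{-1}\psi$ and $\sigma$ by $u^{-1}\sigma(\cdot)u$. Now $u_\alpha$ defines a unit of $Z_\sigma\otimes\cO_{\cX_O}$, and $u_\beta=\nu_\sigma(\gamma)u_\alpha$. Therefore $\nu_{\sigma*}\cL=0$. By naturality, $\xi\oplus\sigma(\xi)=0$ in $\Lambda/4\Lambda$, where $\xi$ and $\sigma(\xi)$ commute. The group law is
\[ T\oplus T'=T+T'+\tfrac12\bigl(T^q+T'^q-(T+T')^q\bigr)+(\text{terms of degree}\ge2q-1). \]
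We have $\pi^q=2\pi$ and $\pi^{2q-1}=4\pi$. Dividing by $2\pi$ and reducing gives $\eta+\Delta_\sigma\eta+\eta^q=0$, which proves (2).

The last assertion follows from (2) if $j=1$, and from $\dim L=e+1$ if $j>1$.
\end{proof}

\subsection{A module with general invariants.}\label{s:standard}
Take indeterminates $a_1,b_1,\dots,a_m,b_m$, and $\theta_{ia}$ for $e<i\le N$ and $1\le a\le e$. Adjoin them to $k$ with the Gauss norm. From now on $F$ is the completed strict henselization of this field. Its residue field $\kappa$ is a separable closure of $\tilde k(a_i,b_i,\theta_{ia})$.

Form $D_0$, $\sigma_0$ and $L_0$ as in \ref{x:standard}. Let $s_1,\dots,s_e\in L_0$ be the skew monomials if $j=1$, and all monomials other than $1$ if $j>1$. Since $\kappa$ is separably closed, we can choose $\eta_i^0\in L_0$ with
\[ \eta_a^0+(\eta_a^0)^q=s_a\quad(a\le e),\qquad \eta_i^0+(\eta_i^0)^q=\sum_{a=1}^e\theta_{ia}s_a\quad(i>e). \]
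These elements generate $L_0$. The elements $1,\eta^0_1,\dots,\eta^0_e$ are linearly independent, and for $i>e$ there is $\theta_{i0}\in\kappa$ with
\begin{equation}\label{e:linear}
\eta_i^0=\theta_{i0}+\sum_{a=1}^e\theta_{ia}\eta_a^0 .
\end{equation}
Put $z_i^0=(\eta_i^0)^2$. A framed module over a valued extension of $F$ is \emph{standard} if it is small and $z_i=z_i^0$ for all $i$.

\begin{lemma}\label{l:rankone}
Let $\sigma$ be a symplectic involution of $D_0$, and let $\eta_1,\dots,\eta_N\in L_0$ satisfy $\eta_i+\eta_i^q\in\cS_\sigma$. There is a hermitian module of rank one over $(D_0,\sigma)$ which, for any framing, is small with invariants $\eta_i$.
\end{lemma}

\begin{proof}
Lift $\eta_i+\eta_i^q$ to $y_i\in\Lambda^-$. By Hensel's lemma the field $F(y_i)$ contains a unique $\xi_i$ such that $\log\xi_i=\pi y_i$ and $\xi_i/\pi$ reduces to $\eta_i$. The same uniqueness, applied to $-y_i$, shows that $\sigma(\xi_i)$ is the inverse of $\xi_i$ in $\cG$. So $\cL=\sum\iota_i(\xi_i)\in\cJ(R)$ is trivial modulo $\m$ and satisfies $\nu_{\sigma*}\cL=0$.

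Cover the formal completion of $\cX_O$ by two affine opens $U_1,U_2$, with intersection $U_{12}$. Lift a transition function of $\cL$ to $\gamma\in\Lambda\otimes\cO(U_{12})$ with $\gamma\equiv1$ modulo $\m$. Since $\nu_{\sigma*}\cL=0$, there are $u_\alpha\in\Lambda^+\otimes\cO(U_\alpha)$, congruent to $1$ modulo $\m$, with
\[ v:=\sigma(\gamma)u_1\gamma=u_2+4\epsilon,\qquad \epsilon\in\Lambda^+\otimes\cO(U_{12}). \]
We remove the error term. Put $\gamma'=\gamma(1+2v^{-1}A)$ and $u'_\alpha=u_\alpha+4B_\alpha$, where $A\in\Lambda^+\otimes\cO(U_{12})$ and $B_\alpha\in\Lambda^+\otimes\cO(U_\alpha)$. The condition $\sigma(\gamma')u_1'\gamma'=u_2'$ reads
\[ \epsilon+A+Av^{-1}A+\sigma(\gamma')B_1\gamma'-B_2=0 . \]
Modulo $\m$, solving it amounts to solving $A+A^2=\epsilon$ in $(\Lambda^+/\m\Lambda^+)\otimes H^1(\cX_\kappa,\cO)$, with $A$ in a fixed space of \v Cech representatives. The left side is an additive polynomial map whose differential is the identity. It is surjective because $\kappa$ is separably closed. At such an approximate solution the linearized equation is $(A,B_1,B_2)\mapsto A+B_1-B_2$ modulo $\m$, which is surjective. Newton's method then gives an exact solution.

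The data $\gamma',u'_1,u'_2$ define a hermitian module on the rigid curve $X_F$, and it is algebraic by GAGA. It has a formal lattice which reduces to $\cL$. Local bases of the lattice of any framing differ from those of this lattice by invertible sections of $D_0\otimes\cO(U_\alpha)$. After multiplication by a common scalar these have norm $1$ along the special fibre, so they and their inverses are integral. Hence the two lattices are isomorphic.
\end{proof}

\begin{proposition}\label{p:exists}
There is a standard framed hermitian module over $(D_0,\sigma_0)$.
\end{proposition}

\begin{proof}
For $j=1$ this is \ref{l:rankone}. Let $j\ge3$. By \ref{l:three} we can write each $\eta_i^0$ as a sum of three elements $\eta$ with $\eta+\eta^q$ in $\cS_{\sigma_0}$, $\cS_\sigma$ and $\cS_{\sigma'}$ respectively. Lemma \ref{l:rankone} gives three modules of rank one. After multiplying the last two forms on the left by $u$ and $u'$, all three are hermitian for $\sigma_0$. Take their orthogonal sum with $j-3$ trivial modules, and a diagonal framing. Determinants multiply, so the invariants add.
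\end{proof}

\section{Rational curves}

\subsection{Valuations on the line.}
For $0<\rho<\infty$ give $F(t)$ the Gauss norm $|\sum c_lt^l|_\rho=\max|c_l|\rho^l$. Its value group is $\mathbb R_{>0}$. Its residue field is $\kappa(\tau)$, where $\tau$ is the residue of $t/\lambda$ for some $\lambda\in k$ with $|\lambda|=\rho$.

Let $\rho^-$ and $\rho^+$ be the composites of this valuation with the places $\tau=0$ and $\tau=\infty$. Let $0^+$ and $\infty^-$ be the composites of the places $t=0$ and $t=\infty$ with the valuation of $F$. We call these the \emph{one-sided} valuations. Each has residue field $\kappa$. If $w=\rho^\pm$ is one of them, an inequality between absolute values holds for $w$ exactly when it holds for all $\rho'\ne\rho$ close to $\rho$ on the indicated side. In particular $O_w$ is the increasing union of the rings $O_I=\bigcap_{\rho'\in I}O_{\rho'}$, where $I$ runs over small open intervals on that side.

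\subsection{Constancy of the invariants.}

\begin{theorem}\label{t:rigid}
Let $S$ be the semilocal ring of $\mathbb P^1_F$ at $0$ and $\infty$, and let $D$ be an Azumaya $S$-algebra of degree $n$. Let $E\subset D^j\otimes\cO_{X_S}(dP)$ be a family of framed modules, with $S$-flat quotient and hermitian generic fibre. If the fibre at $0$ is standard, then so is the fibre at $\infty$.
\end{theorem}

\begin{proof}
Call a valuation of $F(t)$ standard if the generic fibre is standard for it. We prove four statements.
\begin{enumerate}[(a)]
\item A one-sided valuation is standard if and only if all nearby $\rho'$ on that side are standard.
\item The valuation $0^+$ is standard. If $\infty^-$ is standard, then so is the fibre at $\infty$.
\item If $0<\rho<\infty$ and $\rho^-$ is standard, then $\rho$ is standard.
\item If $0<\rho<\infty$ and $\rho$ is standard, then $\rho^+$ is standard.
\end{enumerate}
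They imply the theorem: consider the supremum of those $\rho$ for which all of $(0,\rho)$ is standard.

\smallskip
\emph{Proof of} (a). Suppose first that $D$ is fierce for a one-sided valuation $w$, and fix a basis of $\Lambda_w$. For $\rho'$ nearby, the structure constants, the coordinates of the elements $[x,y]/2$ and the values of $c$ on the basis are integral for $\rho'$. They are congruent, for both $w$ and $\rho'$, to the same elements of $O$. By \ref{l:order}, $D$ is fierce for $\rho'$, with the same basis and with residue field $L_w(\tau)$. The lattice at $w$, its flat quotient and the points $p_i(\cL)$ are finitely presented data, so they are defined over some $O_I$. Their base changes to $O_{\rho'}$ are the corresponding data at $\rho'$. Thus the same elements $\xi_i\in D$ serve for $w$ and for all nearby $\rho'$. Being standard is expressed by $\|\xi_i\|\le|\pi|$ and $\|(\xi_i/\pi)^2-\hat z_i\|<1$, where $\hat z_i\in O$ lifts $z_i^0$. So $w$ is standard if and only if the nearby $\rho'$ are.

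It remains to show that $D$ is fierce for $w$ when the nearby $\rho'$ are standard. The inequalities of \ref{d:fierce} pass to $w$, so we need only check the value group. Let $y\in D^\times$, and let $\lambda t^a$ be the dominant monomial of $\Nrd y$ on that side. The residue field at a nearby $\rho'$ is $L_0(\tau)$, since it contains the $\sqrt{z_i^0}$ and has degree $n^2$. By \ref{l:laws}, a scalar multiple of $y$ has a residue whose $n$th power is a nonzero constant times $\tau^a$. Hence $n$ divides $a$, as required.

\smallskip
\emph{Proof of} (b). Lift to $D$ a basis of the order of the fibre at $0$. By \ref{l:order} it shows that $D$ is fierce for $0^+$. The invariants commute with the base change $O_{0^+}\to O$, so $0^+$ is standard.

If $D$ is fierce for $\infty^-$, then localizing $\Lambda_{\infty^-}$ at $t=\infty$ gives the ring of all elements whose reduced norm is regular there. This contains the given Azumaya algebra, which is a maximal order, and so equals it. Now use the base change $O_{\infty^-}\to O$.

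\smallskip
\emph{Proof of} (c). The valuation $\rho$ is a coarsening of $\rho^-$. So the module is small at $\rho$, and its invariants $z_i\in\kappa(\tau)$ are regular at $\tau=0$ with values $z_i^0$. For each $i>e$ apply \ref{l:height} to $1,z_1,\dots,z_e,z_i$. The first hypothesis is \ref{p:relations}. The second follows from \eqref{e:linear}, using the derivations $\partial/\partial\theta_{ia}$ of $\kappa$. Hence all $z_i$ are constant.

\smallskip
\emph{Proof of} (d). Identify the residue field $L_\rho$ with $L_0(\tau)$, so that $\eta_i=\eta_i^0$. We claim that $c(L_0)\subset\kappa$ and that brackets of elements of $L_0$ have no pole at $\tau=\infty$.

If $j>1$, then $1,\eta^0_1,\dots,\eta^0_e$ is a basis of $L_0$. So $c(L_0)\subset\kappa$ by \ref{p:relations}, and the claim follows from \ref{l:poisson} and \ref{l:pole}. If $j=1$, let $\sigma$ be given by \ref{p:relations}. Then $\cS_\sigma$ contains all skew monomials, so $\Delta_\sigma$ and $\Delta_{\sigma_0}$ agree on these and on $1$. By \ref{l:RM} the two operators are equal. By \eqref{e:BV} the bracket is that of $L_0$. Every monomial other than $1$ is a multiple of a bracket, so $c$ vanishes on it. This proves the claim.

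Lift a basis of $L_0$ containing $1$ to $\Lambda_\rho$. By the claim, its span over $O_{\rho^+}$ satisfies the conditions of \ref{l:order}. So $D$ is fierce for $\rho^+$. The elements $\xi_i$ for $\rho^+$ also serve for $\rho$, where $\xi_i/\pi$ has the constant residue $\eta_i^0$. Hence $\rho^+$ is standard.
\end{proof}

\section{The Main Results}

\subsection{Points of the moduli space.}\label{s:points}
Let $M^\circ\subset M_X$ be the open subset where the underlying vector bundle is stable. It is nonempty by the theorem of Narasimhan and Seshadri, since a surface group of genus at least two has a dense image in the compact symplectic group. Over $M^\circ$ the moduli stack is a $\mu_2$-gerbe, and it carries a universal twisted bundle $\mathbf E$.

Let $S$ be a field or a semilocal Dedekind domain over $k$, and let $x\in M^\circ(S)$. The Brauer class of the gerbe at $x$ is killed by $2$. Restricting $\mathbf E$ to $P$ shows that its index divides $2r$, and hence divides $n$. So there is a twisted vector bundle $W$ of rank $n$ over $S$. Put
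\[ D=\End(W),\qquad E=\mathcal Hom(W,\mathbf E). \]
Then $E$ is locally free of rank $j$ over $D\otimes\cO_{X_S}$. Over a field, $W$ is unique up to isomorphism and has a nondegenerate alternating form. So $(D,E)$ is determined by $x$ and is hermitian. Conversely, a hermitian module whose bundle over the algebraic closure is stable arises in this way from a point of $M^\circ$.

\begin{lemma}\label{l:dense}
Every dense open subset $V\subset M^\circ$ has an $F$-point whose module has a standard framing.
\end{lemma}

\begin{proof}
The stack of hermitian modules of rank $j$ over $(D_0,\sigma_0)$ is an $F$-form of the stack of symplectic bundles. So it is smooth and geometrically irreducible. Choose a smooth morphism to it from a connected $F$-variety $B$, with an $F$-point over the module of \ref{p:exists}. This is possible by \cite[6.3]{LMB}. After increasing $d$ and shrinking $B$, the framing extends over $B$ and defines a morphism to the Quot scheme.

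All $F$-points of $B$ close enough to the given one have the same lattice modulo $2$, so they are standard. They are Zariski dense, by the implicit function theorem. One of them therefore maps into $V$.
\end{proof}

\subsection{The bound on the retract dimension.}

\begin{theorem}\label{t:bound}
If $\cX$ satisfies {\rm(H)}, then $\rd(M_X)\ge e(N-e)$.
\end{theorem}

\begin{proof}
Let $(f_1,f_2):M_X\dashrightarrow Y\times\mathbb A^b$ and $\phi:Y\times\mathbb A^b\dashrightarrow M_X$ compose to the identity. Fix a general $y\in\mathbb A^b(k)$. For $x$ in a dense open subset $V\subset M^\circ$, the rational curve
\[ t\longmapsto \phi\Bigl(f_1(x),\frac{f_2(x)+ty}{1+t}\Bigr) \]
is defined at $0$ and $\infty$, with values in $M^\circ$. It joins $x$ to $x'=\phi(f_1(x),y)$. Choose $x\in V(F)$ as in \ref{l:dense}. Then $x'$ is defined over the subfield $F'=k(f_1(x))$ of $F$, whose transcendence degree over $k$ is at most $\dim Y$.

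Let $(D',E')$ be the module of $x'$ over $F'$, and give it a framing. By \ref{s:points} the curve gives a family $(D,E)$ over the semilocal ring $S$ at $0$ and $\infty$. For large $d$, the formation of $\mathrm{Hom}(E,D^j\otimes\cO(dP))$ commutes with base change. So the two chosen framings extend to a homomorphism over $S$. It is injective on both closed fibres, hence injective with flat quotient. By \ref{t:rigid}, $(D',E')$ is standard over $F$.

The value group of $F'$ is $\mathbb R_{>0}$, so $D'$ is already fierce over $F'$. Let $\kappa'$ and $L'$ be the residue fields of $F'$ and $D'$. The order of $D'$ is unimodular, so it generates the order of $D'_F$. Hence the residue field of $D'_F$ is $L'\otimes_{\kappa'}\kappa$, and the invariants $\eta_i^0$ lie in $L'$. The coefficients in \eqref{e:linear} are unique, so all $\theta_{ia}$ lie in $\kappa'$. Therefore
\[ e(N-e)\le\operatorname{trdeg}(\kappa'/\tilde k)\le\operatorname{trdeg}(F'/k)\le\dim Y. \qedhere \]
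\end{proof}

\subsection{Fermat curves and very general curves.}

\begin{lemma}\label{l:fermat}
The Fermat curve of degree $\ell=q-1$ satisfies {\rm(H)} with $N=3^{h-2}$.
\end{lemma}

\begin{proof}
The curve is smooth over $\mathbb Z_2$ and the group $G=\mu_\ell^3/\mu_\ell$ acts on it. We use the classical description of its first cohomology, see \cite{Gr}. The characters that occur are the triples $(a,b,c)$ with $0<a,b,c<\ell$ and $a+b+c\in\{\ell,2\ell\}$. Each occurs once, and the holomorphic ones are those with sum $\ell$. The idempotents of $\mathbb Z_2[G]$ split $\cJ[2^\infty]$ into factors indexed by the orbits of multiplication by $2$. The height of a factor is the size of the orbit, and its dimension is the number of holomorphic characters in it.

Write $a,b,c$ with $h$ binary digits, so that multiplication by $2$ is a cyclic shift. Choose the three leading digits to be $0$ and the three last digits to be $1$. In each of the other $h-2$ positions, let exactly two of the three digits be $1$. Then $a+b+c=\ell$. A shift replaces a sum $s\ell$ by $(2s-u)\ell$, where $u$ is the sum of the leading digits. So the other $h-1$ shifts all have sum $2\ell$.

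We obtain $3^{h-2}$ distinct factors of height $h$ and dimension one. The Witt ring $W(\mathbb F_q)$ acts on each, so each is a Lubin--Tate group for this ring. By \cite{LT}, all such groups are isomorphic to $\cG$ over $O_k$.
\end{proof}

\begin{theorem}\label{t:main}
Let $X$ be a complex curve.
\begin{enumerate}
\item If $X$ is the Fermat curve of degree $2^h-1$ and $2^h\ge 2n^4$, then $\rd(M_X)\ge 2\cdot3^{h-2}$.
\item If $X$ is very general of genus $g\ge 6n^8$, then $\rd(M_X)\ge g^{\log_43}/20$.
\end{enumerate}
\end{theorem}

\begin{proof}
The retract dimension cannot increase under an extension of algebraically closed fields. Every embedding in $k$ of a countable subfield of $\mathbb C$ extends to $\mathbb C$. So it suffices to prove the bounds over $k$.

If $q=2^h\ge2n^4$, then $q>(e+1)^2$. Moreover $N=3^{h-2}\ge3^{4m-1}\ge9e$, so $e(N-e)\ge2N$. Part (1) follows from \ref{t:bound} and \ref{l:fermat}.

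For (2), let $h$ be the largest integer with $\frac32\,4^h\le g$. Then $q\ge2n^4$, and the genus $g_0$ of the Fermat curve satisfies $3g_0\le g$. Choose $g-3g_0+2$ disjoint sections of the Fermat curve over $O_k$. Give them multiplicities $1$ or $2$, with sum divisible by $3$. The resulting divisor is divisible by $3$ in the Picard group, so it defines a cyclic triple cover. This cover is smooth over $O_k$, of genus $g$. It satisfies (H) with the same $N$, because pullback followed by pushforward is multiplication by $3$.

Condition (H) depends only on the curve modulo $2n$. The moduli stack of curves is smooth over $\mathbb Z$. So we can move the \'etale coordinates of our curve by elements of $2nO_k$ and make them algebraically independent over $\mathbb Q$. The new curve satisfies (H) and has generic moduli. It is therefore the base change of any given very general complex curve along a suitable embedding $\mathbb C\to k$. Since $4^h>g/6$, Theorem \ref{t:bound} gives
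\[ \rd(M_X)\ge2\cdot3^{h-2}>\tfrac29\,(g/6)^{\log_43}>g^{\log_43}/20. \qedhere \]
\end{proof}

\end{document}
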